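\documentclass[oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\slope}{\operatorname{slope}}
\newcommand{\inj}{\operatorname{inj}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\gt}{g_4^{\mathrm{top}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title{An exact formula for the signatures of a hyperbolic knot}
\author{Claude}
\date{Autonomous unpublished manuscript}

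\begin{abstract}
We prove an exact formula for the Levine--Tristram signatures of a hyperbolic knot in terms of its geometry. The first term is a multiple of the natural slope of Davies, Juh\'asz, Lackenby and Tomasev. The others are the argument of a theta function of the cusp shape, and a sum over closed geodesics. If only the short geodesics are kept, the error is at most a universal constant times the volume. As an application, we show that the natural slope and the short geodesics determine the topological 4-ball genus, with an error of the same size.
\end{abstract}

\maketitle

\section{Introduction}

The hyperbolic structure on a knot complement determines the knot, and hence its 4-dimensional invariants, but it is far from clear how to read these off from the geometry. Davies, Juh\'asz, Lackenby and Tomasev \cite{DJLT} found a quantitative link. If the meridian and longitude of a hyperbolic knot $K$ act on the cusp by translations $\mu$ and $\lambda$, they set $\slope(K)=\Re(\lambda/\mu)$, and proved that
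\[
|2\sigma(K)-\slope(K)|\le c\,\vol(K)\inj(K)^{-3}.
\]
Here $\inj(K)$ is the least injectivity radius outside the maximal cusp. They also gave an estimate with error $c\vol(K)$, which has a correction term for each short geodesic that links $K$ an odd number of times. The relation was found experimentally, and it leaves open what the difference $2\sigma(K)-\slope(K)$ actually is. In this paper we compute this difference exactly, and we do the same for the other Levine--Tristram signatures $\sigma_\omega(K)$.

We need some notation. The holonomy $\pi_1(S^3\setminus K)\to\mathrm{PSL}_2(\CC)$ is unique up to conjugacy and complex conjugation. We choose it so that the \emph{cusp shape} $\tau=\lambda/\mu$ has positive imaginary part. The holonomy of a closed geodesic $\gamma$ is conjugate to $\zeta\mapsto q_\gamma\zeta$ for a unique \emph{multiplier} $q_\gamma$ with $|q_\gamma|<1$, and the length of $\gamma$ is $\ell_\gamma=-\log|q_\gamma|$. We write $\lk(\gamma)$ for its linking number with $K$, whose sign will not matter. Sums over $\gamma$ always run over primitive unoriented closed geodesics. For $0<s<1$ and $\Im\tau>0$, put
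\[
c_s(\tau)=\arg\left(\frac{i}{\tau}\prod_{m\ge1}\frac{(1-e^{2\pi i(m-1+s)\tau})(1-e^{2\pi i(m-s)\tau})}{(1-e^{2\pi im\tau})^2}\right),
\]
using the continuous branch that vanishes on the imaginary axis. This is bounded by a universal constant on cusp shapes of knots (Lemma~\ref{lem:theta}). A \emph{cutoff} is a smooth, even, compactly supported function $f\colon\RR\to\RR$ that equals $1$ near $0$. Our main result is proved in Section~\ref{sec:main}.

\begin{theorem}\label{thm:exact}
Let $K$ be a hyperbolic knot, let $s\in(0,1)$ be rational, and let $\omega=e^{2\pi is}$. For any cutoff $f$,
\begin{multline*}
\sigma_\omega(K)=2s(1-s)\slope(K)-\frac2\pi c_s(\tau)\\
-\frac2\pi\lim_{L\to\infty}\sum_\gamma\sum_{k\ge1}\frac{|1-\omega^{k\lk(\gamma)}|^2}{k}\,\Im\Bigl(\frac{q_\gamma^k}{1-q_\gamma^k}\Bigr)f\Bigl(\frac{k\ell_\gamma}{L}\Bigr).
\end{multline*}
The sum is finite for each $L$, and it differs from its limit by $O(1/L)$.
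\end{theorem}

When $\omega=-1$, only geodesics with odd linking number contribute:
\[
2\sigma(K)-\slope(K)=-\frac4\pi c_{1/2}(\tau)-\frac{16}\pi\lim_{L\to\infty}\sum_{\lk(\gamma)\text{ odd}}\ \sum_{k\text{ odd}}\frac1k\Im\Bigl(\frac{q_\gamma^k}{1-q_\gamma^k}\Bigr)f\Bigl(\frac{k\ell_\gamma}{L}\Bigr).
\]

The formula also explains why the natural slope appears. Without the cutoff, the inner sum in Theorem~\ref{thm:exact} is $\Theta(q_\gamma,\omega^{\lk(\gamma)})$, where for $|q|<1=|z|$ we set
\begin{equation}\label{eq:Theta}
\Theta(q,z)=\sum_{k\ge1}\frac{|1-z^k|^2}{k}\Im\frac{q^k}{1-q^k}=\arg\prod_{m\ge1}\frac{(1-zq^m)(1-z^{-1}q^m)}{(1-q^m)^2}.
\end{equation}
The two cusp terms add up to $-\frac2\pi\Theta(e^{-2\pi i/\tau},\omega)$. Thus the cusp behaves as one more geodesic, with linking number one, and the natural slope comes from the exponential factor in Jacobi's transformation of the theta function.

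Our second result controls the truncated sum uniformly in $K$ and $\omega$. Fix the universal constant $\eps>0$ of Section~\ref{sec:eta}, and put
\[
\Phi_K(s)=2s(1-s)\slope(K)-\frac2\pi\sum_{\ell_\gamma<\eps}\Theta\bigl(q_\gamma,e^{2\pi is\lk(\gamma)}\bigr).
\]

\begin{theorem}\label{thm:volume}
There is a constant $c_1$ such that, for every hyperbolic knot $K$ and every rational $s\in(0,1)$, with $\omega=e^{2\pi is}$,
\[
|\sigma_\omega(K)-\Phi_K(s)|\le c_1\vol(K),\qquad
|\sigma_\omega(K)-2s(1-s)\slope(K)|\le c_1\frac{\vol(K)}{\inj(K)}.
\]
\end{theorem}

\subsection{An application to 4-ball genus}
In \cite{DJLT}, the signature estimate is used to bound the topological 4-ball genus $\gt(K)$ from below by $|\slope(K)|/4$, less an error term. With the whole signature function under control, we can prove the converse. This is done in Section~\ref{sec:genus}.

\begin{theorem}\label{thm:genus}
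There is a constant $c_2$ such that every hyperbolic knot $K$ satisfies
\[
\Bigl|\gt(K)-\frac12\max_{s}|\Phi_K(s)|\Bigr|\le c_2\vol(K),\qquad
\Bigl|\gt(K)-\frac{|\slope(K)|}4\Bigr|\le c_2\frac{\vol(K)}{\inj(K)}.
\]
\end{theorem}

\subsection{Spectral asymmetry}
Let $Y$ be a closed oriented hyperbolic 3-manifold, and let $\chi\colon\pi_1(Y)\to U(1)$ be a character. Consider the operator $*d$ on 1-forms with values in the associated flat line bundle. For real $t\neq0$, let $N_\chi(t)$ be the number of its eigenvalues strictly between $0$ and $t$. This number cannot be bounded in terms of $t$ and the volume, because long Margulis tubes carry many small eigenvalues \cite{DM}. The main analytic step of the paper, in Section~\ref{sec:asym}, shows that these cancel in the signed count
\[
n_\chi(t)=N_\chi(t)-N_\chi(-t).
\]

\begin{theorem}\label{thm:asym}
There is a constant $c_3$ such that $|n_\chi(t)|\le c_3(1+t)^4\vol(Y)$ for all $Y$, all $\chi$, and all $t>0$.
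\end{theorem}

\subsection{Methods and earlier work}
We apply the Selberg trace formula to the $p$-surgery on $K$, and let $p\to\infty$. For closed manifolds, the expression of eta invariants by closed geodesics is due to Millson \cite{Millson} and Moscovici--Stanton \cite{MS}. We use it with compactly supported test functions, following Lin and Lipnowski \cite{LL}, who obtained bounds in terms of volume and injectivity radius. Park \cite{Park} studied eta invariants and zeta functions of cusped manifolds. Meyerhoff and Neumann \cite{MN} found the asymptotics of the untwisted eta invariant under Dehn filling, and Menal-Ferrer and Porti \cite{MFP} used long fillings in a similar way to study torsion. The description of small eigenvalues in Section~\ref{sec:filling} is analogous to that for manifolds with long cylindrical necks \cite{Muller}. The topological input is a formula of Casson and Gordon \cite{CG}.

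The surfaces in Theorem~\ref{thm:genus} come from Freedman's theory, by way of Feller and Lewark \cite{FL}. To apply their criterion, we split hyperbolic planes off a Hermitian form. Livingston \cite{Liv} treated the corresponding rank problem over $\QQ(t)$ modulo torsion in the Witt group. Our argument borrows from Salberger's method for conic bundles \cite{Sal} and from the usual proof of strong approximation for isotropic groups.

\section{Closed geodesics and the eta invariant}\label{sec:eta}

We use $C$ and $c$ for positive constants that may change from line to line. They are universal unless we say otherwise. The right-handed trefoil has signature $-2$, and $p$-surgery kills $p\mu+\lambda$. Hyperbolic manifolds are oriented by their holonomy, using the standard orientation of upper half-space.

We recall the standard facts about the thick-thin decomposition \cite{BP}. There is a universal $\eps>0$ such that, in any orientable hyperbolic 3-manifold of finite volume, the primitive geodesics of length less than $\eps$ are the cores of disjoint embedded round tubes with the following properties. Each has radius $R\ge2$. The injectivity radius is at least $c$ along their boundaries and, if the manifold is closed, everywhere outside them. The number of tubes and the total area of their boundaries are at most $C$ times the volume.

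\begin{lemma}\label{lem:theta}
For $\Im T>0$ and $0<s<1$,
\[
\Theta(e^{-2\pi i/T},e^{2\pi is})=c_s(T)-\pi s(1-s)\Re T .
\]
Moreover, $|c_s(\tau)|\le C$ whenever $\tau$ is the cusp shape of a knot.
\end{lemma}

\begin{proof}
Let $P(q,z)$ be the product in \eqref{eq:Theta}. The function
\[
E(w,T)=\pi^{-1}\sin(\pi w)\,P(e^{2\pi iT},e^{2\pi iw})
\]
is Jacobi's odd theta function divided by its derivative at $w=0$. So it satisfies $E(w/T,-1/T)=T^{-1}e^{\pi iw^2/T}E(w,T)$; see \cite[Chapter~21]{WW}. Put $w=sT$ and use $\sin(\pi sT)=\frac i2e^{-\pi isT}(1-e^{2\pi isT})$. We find that $2\sin(\pi s)P(e^{-2\pi i/T},e^{2\pi is})$ equals $e^{-\pi is(1-s)T}$ times the expression whose argument is $c_s(T)$. Both sides of the claimed identity are continuous and vanish on the imaginary axis, so they agree.

On the maximal cusp torus, every essential curve has length at least $1$, and $|\mu|\le6$; see \cite[Section~2]{DJLT}. So the area is at least $\sqrt3/2$, and $\Im\tau\ge\sqrt3/72$. The $m$-th factor in $c_s(\tau)$ therefore has argument at most $Ce^{-cm}$ in absolute value.
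\end{proof}

Now let $Y$ be closed and hyperbolic, with a character $\chi$. Let $t_j$ be the non-zero eigenvalues of $*d$ on twisted 1-forms. Their eta invariant $\eta_\chi(Y)$ is also that of the twisted odd signature operator \cite{APS}. We use the odd part of the Selberg trace formula \cite{Millson,MS,BO}; see also \cite{LL}.

\begin{theorem}\label{thm:trace}
For every smooth, odd, compactly supported function $H$,
\[
\sum_j\int_\RR H(x)\sin(t_jx)\,dx=2\sum_\gamma\sum_{k\ge1}\ell_\gamma\bigl(\chi(\gamma)^k+\chi(\gamma)^{-k}\bigr)\Im\Bigl(\frac{q_\gamma^k}{1-q_\gamma^k}\Bigr)H(k\ell_\gamma).
\]
\end{theorem}

Sign conventions vary in the literature. Ours can be checked against the Euclidean screw motion $(\zeta,z)\mapsto(e^{i\theta}\zeta,z+\ell)$, which corresponds to $q=e^{-\ell-i\theta}$. There $e^{itz}d\zeta$ has eigenvalue $t$, and is invariant when $t\ell+\theta\in2\pi\ZZ$.

For a cutoff $f$, let $\hat f(t)=\int_\RR f(x)\cos(tx)\,dx$, so that $\frac1\pi\int_0^\infty\hat f=1$. Let $\Theta_f(q,z)$ be the series in \eqref{eq:Theta}, with its $k$-th term multiplied by $f(-k\log|q|)$.

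\begin{proposition}\label{prop:eta}
For every cutoff $f$,
\[
\eta_\chi(Y)-\eta_1(Y)=-\frac2\pi\sum_\gamma\Theta_f(q_\gamma,\chi(\gamma))+\frac1\pi\int_0^\infty\hat f(t)\bigl(n_\chi(t)-n_1(t)\bigr)\,dt .
\]
\end{proposition}

\begin{proof}
For $u>0$, apply Theorem~\ref{thm:trace} to $H_u(x)=-f'(x/u)/(\pi u)$. The left side is $\Sigma(u)=\sum_jh(ut_j)$, where $h(t)=t\hat f(t)/\pi$. It decays rapidly as $u\to\infty$. It vanishes for small $u$, as the right side does. For large $\Re z$,
\[
\int_0^\infty u^{z-1}\Sigma(u)\,du=\Bigl(\sum_j\operatorname{sign}(t_j)|t_j|^{-z}\Bigr)\int_0^\infty u^{z-1}h(u)\,du .
\]
Continuing to $z=0$ gives $\eta_\chi(Y)=\int_0^\infty\Sigma(u)\,du/u$. The integral over $u\ge1$ is
\[
\sum_j\frac{\operatorname{sign}(t_j)}{\pi}\int_{|t_j|}^\infty\hat f=\frac1\pi\int_0^\infty\hat f(t)n_\chi(t)\,dt .
\]
For $u\le1$, use the right side of the trace formula and $\int_0^1H_u(x)\,du/u=f(x)/(\pi x)$. Then subtract the same identity for the trivial character.
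\end{proof}

\section{Proof of Theorem~\ref{thm:asym}}\label{sec:asym}

The \emph{index} of a Hermitian form is the largest dimension of a negative definite subspace. On twisted 1-forms, set
\[
Q(\alpha)=\int_Yd\alpha\wedge\bar\alpha,\qquad G_t(\alpha)=\|d\alpha\|^2-tQ(\alpha).
\]
By the Hodge decomposition, both $G_t(\alpha)$ and $G_t(\alpha)+\|d^*\alpha\|^2$ have index $N_\chi(t)$. This lets us count positive and negative eigenvalues separately by variational methods.

In a tube, we use positively oriented coordinates $(r,\theta,z)$, with metric
\[
dr^2+\sinh^2r\,d\theta^2+\cosh^2r\,dz^2 .
\]
The tori $r=\mathrm{const}$ are quotients of the $(\theta,z)$-plane by a lattice $\Gamma$. A twisted form on the tube is an orthogonal sum of \emph{modes}. The mode of frequency $\xi\in\RR^2$ is $e^{i(\xi_1\theta+\xi_2z)}$ times a form invariant under $\partial_\theta$ and $\partial_z$, and $\xi$ runs over a coset of the dual lattice of $\Gamma$. For $\xi\ne0$, the Killing field $Z_\xi=(\xi_1\partial_\theta+\xi_2\partial_z)/|\xi|$ satisfies
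\begin{equation}\label{eq:killing}
\mathcal L_{Z_\xi}\alpha=i|\xi|\alpha\ \text{ on this mode},\qquad |Z_\xi|+|\nabla Z_\xi|\le C\cosh r .
\end{equation}
Let $I_\xi(t)$ be the index of $G_t$ on modes of frequency $\xi$ supported in $1<r<R$.

\begin{lemma}\label{lem:mode}
We have $|I_\xi(t)-I_\xi(-t)|\le C(1+|t|)$.
\end{lemma}

\begin{proof}
Rotate the $(\theta,z)$-plane to get coordinates $(x_1,x_2)$ in which the mode is
\[
\alpha=e^{i|\xi|x_1}(w\,dr+a\,dx_1+b\,dx_2),
\]
where $w$, $a$, $b$ are functions of $r$. Put $y=a'-i|\xi|w$. Then
\[
d\alpha=e^{i|\xi|x_1}\bigl(dr\wedge(y\,dx_1+b'\,dx_2)+i|\xi|b\,dx_1\wedge dx_2\bigr).
\]
After an integration by parts, $G_t(\alpha)$ is a positive constant times
\begin{equation}\label{eq:1d}
\int_1^R\Bigl(\ip{A(y,b')}{(y,b')}+V|b|^2-2t\Re(y\bar b)\Bigr)dr,\qquad V=\frac{|\xi|^2}{\sinh r\cosh r}.
\end{equation}
Here $A=(a_{ij})$ is a real symmetric matrix with eigenvalues $\coth r$ and $\tanh r$, so $A=I+O(e^{-2r})$. If $\xi\neq0$, then $y$ and $b$ are arbitrary. If $\xi=0$, they are subject only to $\int y=0$, which affects the index by at most one. So we may work with \eqref{eq:1d}.

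Let $r_0$ be the point of $[1,R]$ nearest to $\log|\xi/t|$, with $r_0=1$ if $\xi=0$. On $(1,r_0)$, we have $V\ge4t^2$, so the integrand is non-negative. Imposing $b(r_0)=0$ changes the index by at most one. It therefore suffices to find the index on $[r_0,R]$, where $\int V\le Ct^2$.

Minimising over $y$ leaves a Sturm--Liouville form in $b$ with positive leading coefficient. Its index is the number of zeros in $(r_0,R)$ of a non-zero real solution of the Euler--Lagrange equation with $b(r_0)=0$. In terms of $P=(a_{12}y+a_{22}b')/t$, that equation is
\[
(y,b')=tA^{-1}(b,P),\qquad P'=Vb/t-y .
\]
Write $(b,P)$ as a multiple of $(\sin\vartheta,\cos\vartheta)$, with $\vartheta(r_0)=0$. Then
\[
\vartheta'=t\bigl(1+O(e^{-2r})\bigr)-(V/t)\sin^2\vartheta ,
\]
and $\vartheta$ crosses each multiple of $\pi$ in the same direction. Hence
\[
I_\xi(t)=|t|(R-r_0)/\pi+O(1+|t|).
\]
The main term is even in $t$.
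\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asym}]
By the Weitzenb\"ock formula, $G_t(\alpha)+\|d^*\alpha\|^2$ is the integral of
\begin{equation}\label{eq:weitz}
|\nabla\alpha|^2-2|\alpha|^2-t\Re\ip{*d\alpha}{\alpha}\ \ge\ \tfrac12|\nabla\alpha|^2-(2+t^2)|\alpha|^2 .
\end{equation}
Cut $Y$ along the tori $r=1$ and $r=R$ in each tube. Then $N_\chi(t)$ is at most the sum of the indices of the integrals of \eqref{eq:weitz} over the pieces, with no boundary conditions.

The complement of the tubes has bounded geometry. It is covered, with bounded overlap, by at most $C(1+|t|)^3\vol(Y)$ balls and half-balls of radius $c/(1+|t|)$. By the Poincar\'e inequality on these, its index is at most $C(1+|t|)^3\vol(Y)$.

In a tube, the index is a sum over frequencies. By \eqref{eq:killing}, a mode satisfies $|\xi||\alpha|\le Ce^R(|\nabla\alpha|+|\alpha|)$. So \eqref{eq:weitz} is non-negative unless $|\xi|\le C(1+|t|)e^R$, in which case we call $\xi$ \emph{low}. The lattice $e^R\Gamma$ is uniformly bi-Lipschitz to that of the boundary torus, so its non-zero vectors have length at least $c$. Its dual therefore has a fundamental domain of diameter at most $C$. It follows that the number of low frequencies is at most $C(1+|t|)^2$ times the area of the boundary torus. Over all tubes, there are at most $C(1+|t|)^2\vol(Y)$ of them.

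Fix a low frequency. On $r\le1$, a mode is determined by its values on a meridian disc of radius one, so the Poincar\'e inequality on that disc bounds the index by $C(1+|t|)^2$. On $1\le r\le R$, vanishing at both ends imposes six linear conditions on the mode. When they hold, the integral of \eqref{eq:weitz} is at least $G_t(\alpha)$. So this index is at most $I_\xi(t)+6$.

In the other direction, forms supported in the tubes extend by zero to $Y$. Altogether,
\[
0\le N_\chi(t)-\sum_{\text{tubes}}\ \sum_{\xi\text{ low}}I_\xi(t)\le C(1+|t|)^4\vol(Y).
\]
The low frequencies are the same for $t$ and $-t$, so Lemma~\ref{lem:mode} finishes the proof.
\end{proof}

\section{Long Dehn fillings}\label{sec:filling}

Fix $K$ and $s$. In this section, constants may depend on both. Let $p$ be a large positive integer with $ps\in\ZZ$. Let $Y_p$ be the $p$-surgery on $K$, and let $\chi$ be its character that sends the meridian to $\omega$.

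We use the following form of the hyperbolic Dehn surgery theorem \cite{NZ,BP}. The manifolds $Y_p$ are hyperbolic, have volume less than $\vol(K)$, and converge geometrically to $S^3\setminus K$. The surgery core is a geodesic with an embedded tube of radius $R+1$, where $R=R_p\to\infty$. The complement $X$ of the open tube of radius $R$ converges smoothly to the complement of a cusp neighbourhood in $S^3\setminus K$. The meridian and longitude translate the coordinate $z+i\theta$ by numbers $u$ and $v$ with
\[
pu+v=2\pi i,\qquad \tau_p:=v/u\to\tau ,
\]
and the lattices $e^R\Gamma$ stay in a compact family. Put $T=p+\tau_p$. Then $u=2\pi i/T$, so the core has multiplier $e^{-2\pi i/T}$. Also put
\[
\delta=\arg(\tau_p/T)\in(0,\pi),
\]
which tends to $\arg\tau$. For real $x$, let $J(x)$ be the number of points of $\delta+\pi\ZZ$ strictly between $0$ and $x$.

\begin{proposition}\label{prop:small}
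There are $t_0>0$ and $C$ such that, for $p$ large and $0<|t|\le t_0$, the manifold $Y_p$ satisfies
\[
N_\chi(t)=0\qquad\text{and}\qquad J\bigl(t(R-C)\bigr)\le N_1(t)\le J\bigl(t(R+C)\bigr).
\]
\end{proposition}

\begin{proof}
We first treat both characters together. Every non-zero frequency has $|\xi|\ge ce^R$. For the trivial character, this follows from the compactness of the family $e^R\Gamma$. For $\chi$, it holds because $|u|\le Ce^{-R}$ and $\chi(\mu)\ne1$, and in this case the zero frequency does not occur.

Given a smooth 1-form $\alpha$, write $\alpha=\alpha^0+\alpha^1$ on $r\le R+1$, where $\alpha^0$ is the zero mode. Set
\[
D^2=\|d\alpha\|^2-\|d\alpha^0\|^2_{\{r\le R\}} .
\]
On each non-zero mode, let $\mathcal H$ be contraction with $-iZ_\xi/|\xi|$. By \eqref{eq:killing} and Cartan's formula, $\mathcal H$ is uniformly bounded in $L^2$ and $d\mathcal H+\mathcal Hd=1$. Choose a function $\zeta(r)$ with bounded derivative that is $1$ for $r\le R$ and vanishes near $R+1$. Put
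\[
\beta=\zeta\,\mathcal Hd\alpha^1,\qquad \alpha'=\alpha-d(\zeta\,\mathcal H\alpha^1)-\beta .
\]
Then $\alpha'=\alpha^0$ on $r\le R$, and $\|\beta\|+\|d\beta\|+\|d\alpha'\|_X\le CD$. Since $\beta$ has no zero mode,
\begin{equation}\label{eq:Qprime}
Q(\alpha)=Q(\alpha'+\beta)=Q(\alpha')+O(D^2).
\end{equation}

Call a form on $X$ \emph{relative} if its pull-back to $\partial X$ is zero. By Hodge theory, any relative 1-form $\beta'$ can be changed by a closed relative form so that $\|\beta'\|\le C\|d\beta'\|$. The constant is uniform because the metrics on $X$ converge. Such a change does not affect $\int_Xd\alpha'\wedge\bar\alpha'$ when it is made to $\alpha'$, by Stokes' theorem.

For the character $\chi$, we have $\alpha^0=0$, so $\alpha'$ is a relative form on $X$. Hence $|Q(\alpha)|\le C\|d\alpha\|^2$. Applied to an eigenform, this gives $|t_j|\ge1/C$, which proves the first claim.

Now take the trivial character. Let $\nu^{-2}$ be the covolume of $\Gamma$, and set
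\[
\phi=\nu(\sin\delta\,d\theta+\cos\delta\,dz),\qquad\phi^\perp=\nu(\cos\delta\,d\theta-\sin\delta\,dz).
\]
These have bounded norm on $R\le r\le R+1$. As $\arg v=\pi/2+\delta$, the form $\phi$ vanishes on the longitude. So it extends to a real closed form on $X$ with bounded $L^2$ norm.

For $\rho\ge1$, consider the forms $\nu(a(r)\,d\theta+b(r)\,dz)$ on an abstract tube of radius $\rho$ with the same core, subject to being a multiple of $\phi$ at $r=\rho$. On these, $*d$ is self-adjoint with discrete spectrum. Call its domain $\mathcal E_\rho$. The eigenvalue equation is
\[
a'=t\,b\tanh r,\qquad b'=-t\,a\coth r .
\]
Up to scale, just one solution is square integrable at $r=0$, and it has $a(0)=0$. Write it as a multiple of $(\sin\vartheta_t,\cos\vartheta_t)$, with $\vartheta_t(0)=0$. Then $\vartheta_t(\rho)$ increases with $t$, and $t$ is an eigenvalue exactly when $\vartheta_t(\rho)\in\delta+\pi\ZZ$. So $G_t$ has index $J(\vartheta_t(\rho))$ on $\mathcal E_\rho$. For $|t|\le1$, we have $\vartheta_t(1)=O(t)$, and $\vartheta_t'=t(1+O(e^{-2r}))$ when $r\ge1$. Therefore
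\begin{equation}\label{eq:phase}
\vartheta_t(\rho)=t\rho+O(t).
\end{equation}

An element of $\mathcal E_R$ extends over $X$ by a multiple of $\phi$, without changing $G_t$. This gives the lower bound for $N_1(t)$.

For the upper bound, discard the $dr$ component of $\alpha^0$, which affects neither $d\alpha^0$ nor $d\alpha^0\wedge\bar\alpha^0$. Let $e_1\phi+e_2\phi^\perp$ be its value at $r=R$. By Stokes' theorem,
\[
|e_2|=\Bigl|\int_Xd\alpha'\wedge\phi\Bigr|\le CD .
\]
For $B\ge1$, define
\[
\beta_B=e_1\phi+e_2\Bigl(1-\frac{r-R}B\Bigr)\phi^\perp\quad\text{on }R\le r\le R+B .
\]
Then $\int d\beta_B\wedge\bar\beta_B=-e_2\bar e_1$ for every $B$, and $\|d\beta_B\|^2\le CD^2/B$. Extend $\beta_1$ over $X$ by $e_1\phi$. The difference $\alpha'-\beta_1$ is relative, and its exterior derivative has norm at most $CD$. After changing it by a closed relative form, we may assume that its own norm is at most $CD$. Expanding, and integrating one cross term by parts, gives
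\[
\int_Xd\alpha'\wedge\bar\alpha'=-e_2\bar e_1+O(D^2).
\]
Let $\tilde\alpha\in\mathcal E_{R+B}$ be $\alpha^0$ on $r\le R$, and $\beta_B$ beyond. By \eqref{eq:Qprime}, we have $Q(\alpha)=Q(\tilde\alpha)+O(D^2)$. Hence
\[
G_t(\alpha)\ge G_t(\tilde\alpha)+(1-C/B-C|t|)D^2 .
\]
Fix $B$ large and $t_0$ small, so that the last term is non-negative. As $\alpha\mapsto\tilde\alpha$ is linear, $N_1(t)\le J(\vartheta_t(R+B))$. Now use \eqref{eq:phase}.
\end{proof}

\section{Proofs of Theorems~\ref{thm:exact} and~\ref{thm:volume}}\label{sec:main}

We keep the notation of Section~\ref{sec:filling}. For a cutoff $f$, let
\[
S_f=\sum_\gamma\Theta_f(q_\gamma,\omega^{\lk(\gamma)}),\qquad
W_p(f)=\frac1\pi\int_0^\infty\hat f(t)\bigl(n_\chi(t)-n_1(t)\bigr)\,dt .
\]
The first is a sum over the geodesics of $S^3\setminus K$, and the second is computed on $Y_p$.

\begin{proposition}\label{prop:limit}
For every cutoff $f$, the limit of $W_p(f)$ exists, and
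\[
\sigma_\omega(K)=2s(1-s)\slope(K)-\frac2\pi c_s(\tau)-\frac2\pi S_f+\Bigl(1-\frac2\pi\arg\tau\Bigr)+\lim_{p\to\infty}W_p(f).
\]
\end{proposition}

\begin{proof}
We apply Proposition~\ref{prop:eta} to $Y_p$. A closed geodesic of bounded length that is not a multiple of the core cannot lie in the tube, so it stays within a bounded distance of $X$. Closed geodesics in negative curvature are non-degenerate. So, by smooth convergence, the primitive ones of bounded length other than the core converge bijectively to those of $S^3\setminus K$, together with their multipliers and values of $\chi$. Their contribution to $\sum_\gamma\Theta_f$ tends to $S_f$.

The core has multiplier $q=e^{-\ell+i\theta_0}=e^{-2\pi i/T}$, where $\ell=O(p^{-2})$ and $p\theta_0\to-2\pi$. We claim that $\Theta(q,\omega)-\Theta_f(q,\omega)\to0$. Expand $q^k/(1-q^k)$ as a geometric series. The difference is then the imaginary part of a fixed linear combination of the three sums
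\[
\sum_{m\ge1}\sum_{k\ge1}\ell\,h_m(k\ell)\,(ze^{im\theta_0})^k,\qquad h_m(x)=\frac{(1-f(x))e^{-mx}}x,\quad z\in\{1,\omega,\bar\omega\}.
\]
The $L^1$ norm and total variation of $h_m$ on $(0,\infty)$ are at most $Ce^{-cm}$, with constants depending on $f$. By summation by parts, the inner sum is at most
\[
Ce^{-cm}\min\bigl(1,\ \ell/|1-ze^{im\theta_0}|\bigr).
\]
For fixed $m$ and large $p$, the denominator is at least $c/p$. The claim follows by dominated convergence.

Since $ps\in\ZZ$, the infinite products in $c_s(T)$ and $c_s(\tau_p)$ agree factor by factor. Also $\arg T\to0$. So Lemma~\ref{lem:theta} gives
\[
\Theta(q,\omega)=c_s(\tau)+\arg\tau-\pi s(1-s)\bigl(p+\slope(K)\bigr)+o(1).
\]
We conclude that
\begin{multline*}
\eta_\chi(Y_p)-\eta_1(Y_p)=2s(1-s)\bigl(p+\slope(K)\bigr)\\-\frac2\pi\bigl(c_s(\tau)+\arg\tau+S_f\bigr)+W_p(f)+o(1).
\end{multline*}
On the other hand, by the Atiyah--Patodi--Singer theorem \cite{APS} and the surgery formula of Casson and Gordon \cite[Lemma~3.1]{CG},
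\[
\eta_\chi(Y_p)-\eta_1(Y_p)=\pm\bigl(\sigma_\omega(K)-1+2ps(1-s)\bigr).
\]
Theorem~\ref{thm:asym} shows that $W_p(f)$ is bounded. So the sign is $+$, the terms linear in $p$ cancel, and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Let $f_L(x)=f(x/L)$, so that $\hat f_L(t)=L\hat f(Lt)$. By Proposition~\ref{prop:limit}, it suffices to show that
\[
\lim_{p\to\infty}W_p(f_L)=-\Bigl(1-\frac2\pi\arg\tau\Bigr)+O(1/L).
\]
By Theorem~\ref{thm:asym} and the rapid decay of $\hat f$, the range $t\ge t_0$ contributes $O(1/L)$, uniformly in $p$. For $t\le t_0$, we use Proposition~\ref{prop:small}. There $n_\chi(t)=0$, and
\[
n_1(t)=J(tR)-J(-tR)
\]
unless $tR$ is within $Ct$ of $\pm\delta+\pi\ZZ$. In that case the two sides differ by a bounded amount.

The function $J(x)-J(-x)$ is $\pi$-periodic on $x>0$, with mean $1-2\delta/\pi$. As $R\to\infty$, the function $J(tR)-J(-tR)$ of $t$ therefore converges weakly to the constant $1-\frac2\pi\arg\tau$. The exceptional set has limiting density $O(t)$ near $t$, so in the limit it contributes at most
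\[
C\int_0^\infty L|\hat f(Lt)|\,t\,dt=O(1/L).
\]
Since $\frac1\pi\int_0^{t_0}\hat f_L=1+O(1/L)$, the proof is complete.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:volume}]
Constants are universal again. Fix a cutoff $f$ supported in $(-\eps,\eps)$. By Theorem~\ref{thm:asym}, we have $|W_p(f)|\le C\vol(K)$. The terms $c_s(\tau)$ and $\arg\tau$ are bounded, and $\vol(K)>2$. For a geodesic of length $\ell<\eps$,
\[
|\Theta(q,z)-\Theta_f(q,z)|\le C\sum_{k\ell\ge c}\frac1{k(e^{k\ell}-1)}\le C .
\]
There are at most $C\vol(K)$ such geodesics. So Proposition~\ref{prop:limit} gives the first inequality.

The product in \eqref{eq:Theta} shows that $|\Theta(q_\gamma,z)|\le2\pi\sum_{m\geq 1}e^{-m\ell_\gamma}\le2\pi/\ell_\gamma$. A closed geodesic cannot lie in the cusp, so $\ell_\gamma\ge2\inj(K)$. Also $\inj(K)\le1.82$ by \cite[Section~3]{DJLT}. The second inequality follows.
\end{proof}

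\section{The topological 4-ball genus}\label{sec:genus}

Let $\widehat\sigma(K)$ be the maximum of $|\sigma_\omega(K)|$ over those $\omega$ that are not roots of the Alexander polynomial. Then $\widehat\sigma(K)\le2\gt(K)$; see \cite{Powell}. Let $m(K)$ be the least number of generators of the Alexander module. We need the following converse.

\begin{proposition}\label{prop:upper}
Every knot satisfies $\gt(K)\le\widehat\sigma(K)/2+m(K)+5$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:genus}, assuming Proposition~\ref{prop:upper}]
The number $m(K)$ is at most the rank of the knot group, which is at most $C\vol(K)$ by \cite{Gel}. So $|\gt(K)-\widehat\sigma(K)/2|\le C\vol(K)$. The signature function is locally constant away from the finitely many roots of the Alexander polynomial, and $\Phi_K$ is continuous. Both inequalities now follow from Theorem~\ref{thm:volume}, as the maximum of $2s(1-s)$ is $1/2$.
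\end{proof}

The rest of this section is algebraic, and we reuse some letters. Let $\Lambda=\ZZ[t^{\pm1}]$, with $\bar t=t^{-1}$, and put $x=t+t^{-1}$. A \emph{lattice} over a ring $R$ with involution is a free module $E$ of finite rank with a Hermitian form, linear in the first variable. We write $h(v)=\ip vv$. A vector $v$ is \emph{isotropic} if $h(v)=0$, and \emph{unimodular} if $\ip Ev=R$. A \emph{hyperbolic pair} consists of isotropic vectors $u$, $u'$ with $\ip u{u'}=1$. If $\frac12\in R$, then any unimodular isotropic $u$ lies in one: when $\ip wu=1$, take $u'=w-\frac12h(w)u$.

Let $\varrho(E)$ be the least rank of the Gram matrix modulo a maximal ideal. It does not decrease under change of ring. A lattice over $\Lambda$ or $\QQ[t^{\pm1}]$ is \emph{indefinite at} $\omega\in S^1$ if its Gram matrix at $t=\omega$ has eigenvalues of both signs. It is \emph{indefinite} if this holds for all $\omega\in S^1$.

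\begin{lemma}\label{lem:pid}
Let $E$ be a lattice over a principal ideal domain.
\begin{enumerate}
\item The orthogonal complement of $j$ vectors has $\varrho\ge\varrho(E)-2j$.
\item There is a summand of rank $\varrho(E)$ whose primitive vectors are unimodular in $E$.
\item If the ring is $\QQ_p[t^{\pm1}]$ and $\varrho(E)\ge2j+3$, then $E$ contains $j$ mutually orthogonal hyperbolic pairs.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement in (1) is a summand of corank at most $j$. For (2), use the Smith normal form of the Gram matrix. In (3), the summand from (2) has rank at least $5$, so $h$ is a quadratic form on it in at least $10$ variables over $\QQ_p(x)$. Every form in more than $8$ variables over this field has a non-trivial zero \cite{PS,Leep}. Scale it to be primitive, and complete it to a hyperbolic pair. Splitting off this pair lowers $\varrho$ by $2$, and we repeat.
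\end{proof}

\begin{lemma}\label{lem:norm}
Let $\alpha\in\ZZ[x]$ be positive on $[-2,2]$, with $\alpha(2)$ and $\alpha(-2)$ squares. Put $N=2\alpha(2)\alpha(-2)$. Then every $b\in1+N\alpha\ZZ[x]$ equals $\xi\bar\xi-\alpha\zeta\bar\zeta$ for some $\xi,\zeta\in\QQ(t)$.
\end{lemma}

\begin{proof}
Put $d=x^2-4$, so that $\QQ(t)=\QQ(x)(\sqrt d)$. It suffices to show that the Pfister form $\psi=\langle1,-d\rangle\otimes\langle1,-\alpha\rangle\otimes\langle1,-b\rangle$ is hyperbolic over $\QQ(x)$.

At a prime dividing $\alpha$, the element $b$ is a square in the completion. At $x=\pm2$, the same is true of $\alpha$. So $\psi$ is hyperbolic over these completions. Let $\theta\neq\pm2$ be a root of $b$. We claim that the quaternion algebra $(d(\theta),\alpha(\theta))$ splits at every place of $\QQ(\theta)$. At a real place, one of its entries is positive. At a finite place where $\theta$ is not integral, $t^2-\theta t+1$ splits by its Newton polygon, so $d(\theta)$ is a square. Where $\theta$ is integral, $b(\theta)=0$ forces $N\alpha(\theta)$ to be a unit, so the place is odd. Then either $d(\theta)$ is also a unit, or $\theta\equiv\pm2$ and $\alpha(\theta)$ is a square. This proves the claim. So the algebra splits over $\QQ(\theta)$, and $\psi$ is hyperbolic over the completion at $\theta$.

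Thus all second residues of $\psi$ vanish. By Milnor's exact sequence \cite[Chapter~IX]{Lam}, its Witt class comes from $\QQ$. This class vanishes over $\QQ((x-2))$, so it is zero.
\end{proof}

\begin{lemma}\label{lem:local}
Let $E$ be a lattice over $\QQ[t^{\pm1}]$ with $\varrho(E)\ge5$, and let $f\in\QQ[x]$ be irreducible. Suppose that $E$ is indefinite at each $\omega\in S^1$ with $f(\omega+\bar\omega)=0$. Then the $f$-adic completion of $E$ contains a unimodular isotropic vector.
\end{lemma}

\begin{proof}
Modulo $f$, we can view $h$ as a quadratic form of rank at least $5$ over the number field $\QQ[x]/(f)$. It is indefinite at each real place: by hypothesis if $|x|\le2$ there, and because $-1$ is a local norm otherwise. By the Hasse--Minkowski theorem, its non-degenerate part is isotropic. So its zeros are Zariski dense in the quadric $h=0$. The vectors that are not unimodular lie in at most two subspaces of codimension at least $5$. Hence some zero is unimodular. It is a smooth point of the quadric, so it lifts by Hensel's lemma.
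\end{proof}

\begin{lemma}\label{lem:rational}
Let $E$ be an indefinite lattice over $\QQ[t^{\pm1}]$ with non-zero determinant and $\varrho(E)\ge11$. Then $E$ contains a unimodular isotropic vector.
\end{lemma}

\begin{proof}
We first find $v,w\in E$ with $h(v)>0>h(w)$ on $S^1$. At $t=\pm1$, Meyer's theorem gives orthogonal rational vectors $v_\pm$, $w_\pm$ on which $h$ takes the values $1$ and $-1$. The positive vectors of a complex Hermitian form are a path-connected open set. So there is a continuous choice of positive vector along the upper semicircle, running from $v_+$ to $v_-$. Extend it to $S^1$ by complex conjugation. Approximate it uniformly by a vector $v$ of rational Laurent polynomials with $v(\pm1)=v_\pm$. Construct $w$ in the same way. Put
\[
a=h(v),\qquad\alpha=\ip vw\ip wv-h(v)h(w).
\]
These are positive for $x\in[-2,2]$. After multiplying $v$ and $w$ by an integer, $\alpha$ satisfies the hypotheses of Lemma~\ref{lem:norm}. The span $U$ of $v$ and $w$ over $\QQ(t)$ has the diagonal form $\langle a,-a\alpha\rangle$.

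Let $E'=\{v,w\}^\perp$, so that $\varrho(E')\ge7$. Let $\delta=a\alpha$, which has no root in $[-2,2]$. By Lemma~\ref{lem:local}, the completion of $E'$ at each prime factor of $\delta$ contains a hyperbolic pair, and so represents $-a$. By the Chinese remainder theorem, there are $z_0\in E'$ and $b\in\QQ[x]$ with $h(z_0)=-a+\delta^2b$. For $y\in E'$,
\[
h(z_0+\delta y)=-a\bigl(1-\alpha\,e(y)\bigr),\qquad e(y)=\delta b+\ip{z_0}y+\ip y{z_0}+\delta h(y).
\]
Fix a basis of $E'$. Choose a multiple $D$ of $N$ such that $\delta$, $b$, $z_0$ and the Gram matrix are defined over $\ZZ[1/D]$. For each prime $p\mid D$, Lemma~\ref{lem:pid} gives a hyperbolic pair $u$, $u'$ in $E'\otimes\QQ_p$ orthogonal to $z_0$. Then $y_p=u-\frac b2u'$ satisfies $e(y_p)=0$. Now $\ZZ[1/D]$ is dense in $\prod_{p\mid D}\QQ_p$. So we can choose $y$, defined over $\ZZ[1/D]$, so close to each $y_p$ that $e(y)\in N\ZZ[x]$. By Lemma~\ref{lem:norm}, some $z\in U$ has $h(z)=a(1-\alpha e(y))\ne0$. Hence $z+z_0+\delta y$ is a non-zero isotropic vector over $\QQ(t)$.

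The quadric $h=0$ over $\QQ(x)$ is therefore rational, and satisfies weak approximation. By Lemma~\ref{lem:local}, it has a point that is integral and unimodular at every prime dividing $\det E$. Scale this to be a primitive vector of $E$. It remains unimodular at those primes, and at all other primes a primitive vector is unimodular.
\end{proof}

\begin{lemma}\label{lem:integral}
Let $E$ be an indefinite lattice over $\Lambda$ with non-zero determinant and $\varrho(E)\ge11$. Then $E$ contains a unimodular isotropic vector.
\end{lemma}

\begin{proof}
Let $\Lambda_p$ be the $p$-adic completion of $\Lambda$. We first find a unimodular isotropic $e_p\in E\otimes\Lambda_p$. Call a symmetric element \emph{even} if it has the form $c+\bar c$, which in $\Lambda$ means that its constant term is even. The parity of $h(v)$ is additive in $v$. So $E$ has a basis in which all but at most one vector have even $h$. These span a lattice $E_0$ on which $h$ is always even, and $\varrho(E_0)\ge9$.

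The field $\FF_p(x)$ is $C_2$, so Hermitian forms of rank at least $3$ over $\FF_p(t)$ are isotropic. Hence the summand of $E_0/pE_0$ given by Lemma~\ref{lem:pid}(2) has a totally isotropic summand of rank $2$. Lift a basis of it to $u_1,u_2\in E_0$. For one of the vectors $u\in\{u_1,u_2,u_1+u_2\}$, the element $h(u)/p$ is even, say $h(u)=p(c+\bar c)$. Choose $w\in E_0\otimes\Lambda_p$ with $\ip wu=1$, and write $h(w)=b+\bar b$. The contraction mapping theorem gives $\kappa\in p\Lambda_p$ with $\kappa=-pc-\kappa\bar\kappa b$. Then $e_p=u+\kappa w$ is isotropic and unimodular.

By Lemma~\ref{lem:rational}, the lattice $E[1/D]$ has a hyperbolic pair $e$, $e'$ for some even integer $D$. For $p\mid D$, let $T_p=\Lambda_p[1/p]$, which is a principal ideal domain \cite[Chapter~8]{Ked}. Embed $E[1/D]$ as a dense subgroup of $\prod_{p\mid D}E\otimes T_p$. Let $\mathcal C$ be the closure of its set of unimodular isotropic vectors.

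We claim that if $y\in\mathcal C$, and $y'$ is isotropic with $\ip{y'}y=1$, then $y'\in\mathcal C$. Approximate $y$ by a unimodular isotropic $v\in E[1/D]$. Then $\ip{y'}v$ is a unit close to $1$, so after a small rescaling of $y'$ we may assume that $\ip{y'}v=1$. Fix $w\in E[1/D]$ with $\ip wv=1$. The map
\[
z\mapsto z'-\tfrac12h(z')v,\qquad\text{where } z'=z+(1-\ip zv)w,
\]
is continuous and fixes $y'$. It sends $E[1/D]$ to unimodular isotropic vectors of $E[1/D]$. This proves the claim.

By Lemma~\ref{lem:pid}(3), the complement of $e$ and $e'$ in $E\otimes\QQ_p$ contains three orthogonal hyperbolic pairs $u_i$, $u_i'$. Over $T_p$, intersect the spans of the $u_i$ and of the $u_i'$ with $e_p^\perp$. This gives two summands of corank at most one in these spans, so the pairing between them is non-zero modulo every maximal ideal. By the Smith normal form, there is a hyperbolic pair $u$, $u'$ orthogonal to $e$, $e'$ and $e_p$. Complete $e_p$ to a hyperbolic pair $e_p$, $e_p'$ orthogonal to $u$ and $u'$. The vectors
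\[
e,\qquad e'+u',\qquad e_p'+(1-\ip{e_p'}{e'})u,\qquad e_p
\]
are isotropic, and each pairs to $1$ with the next. By the claim, $(e_p)_{p\mid D}\in\mathcal C$. So some unimodular isotropic $v\in E[1/D]$ is congruent to $e_p$ modulo $p(E\otimes\Lambda_p)$ for each $p\mid D$. Then $v$ lies in $E$, and it is unimodular at every maximal ideal of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:upper}]
The Blanchfield pairing of $K$ is presented by a Hermitian matrix $A(t)$ over $\Lambda$ of even size, such that $A(1)$ has signature zero and $A(\omega)$ has signature $\sigma_\omega(K)$ for $\omega\ne1$; see \cite[Section~2.2]{BF}. Choose such a matrix of least size $n$, and write $m=m(K)$. Its cokernel is the Alexander module. So its nullity is at most $m$ at every $\omega$, and also modulo every maximal ideal.

Suppose that $n>\widehat\sigma(K)+2m+10$. Then $\varrho\ge11$. Away from the roots of the Alexander polynomial, $A(\omega)$ has more than $m$ eigenvalues of each sign. By continuity, it has at least one of each sign at the roots. Lemma~\ref{lem:integral} therefore gives an orthogonal summand with matrix $\left(\begin{smallmatrix}0&1\\1&*\end{smallmatrix}\right)$. Its complement is projective, hence free \cite{Swan}. It presents the same pairing and has the same signatures, which contradicts minimality.

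So $n\le\widehat\sigma(K)+2m+10$. Feller and Lewark \cite[Theorem~1.1]{FL} showed that if the Blanchfield pairing is presented by a Hermitian matrix $A(t)$ of size $2g$ with $A(1)$ of signature zero, then $K$ bounds a locally flat surface of genus $g$ in the 4-ball. Hence $\gt(K)\le n/2$.
\end{proof}

\section{Highly twisted knots and random knots}

Suppose that $K\cup C$ is a hyperbolic link, where $C$ is an unknot with $\lk(K,C)=l$. Let $K(n)$ be the result of $n$ full twists along $C$. These knots have bounded volume, and $\slope(K(n))=-l^2n+O(1)$ by \cite[Section~5]{DJLT}. Exactly one primitive geodesic has length tending to zero. It has linking number $\pm l$ and multiplier $e^{-2\pi i/T}$, where $T=n+O(1)$ and $\Im T$ is bounded below. Let $s'$ be the fractional part of $ls$. Theorem~\ref{thm:volume} and Lemma~\ref{lem:theta} give
\[
\sigma_\omega(K(n))=-2n\bigl(l^2s(1-s)-s'(1-s')\bigr)+O(1).
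\]
At $s=1/2$, this agrees with the calculation made with spanning surfaces in \cite[Section~5]{DJLT}.

We have not computed the constants $c_1$, $c_2$ and $c_3$. Nor do we settle the conjectures of \cite[Section~7]{DJLT} on random knots. Theorem~\ref{thm:exact} turns the prediction made there, that $2\sigma(K)-\slope(K)$ is typically of order $\sqrt{\vol(K)}$, into a question about cancellation in an explicit sum over the geodesics with odd linking number.

\end{document}
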